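\documentclass[a4paper,11pt]{article}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\rL}{\mathord{\text{\rm L}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HS}{{\rm HS}}
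\newcommand{\II}{{\rm II}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf Growth of groups and tightness of their $\II_1$ factors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove the following alternative for every finitely generated icc group $\Gamma$: either $\Gamma$ has purely exponential growth for all of its finite generating sets, or the factor $\rL(\Gamma)$ is tight in the sense of Popa, that is, it contains two hyperfinite subfactors over which $\ell^2(\Gamma)$ is an irreducible bimodule. More generally, $\rL(\Gamma)$ is tight as soon as $\Gamma$ satisfies no product set inequality of the form $|AKB| \geq c|A||B|$. This applies to Thompson's groups $T$ and $V$, to icc lattices in arbitrary products of two noncompact groups and to icc lattices of higher rank. In the other direction, it shows that a finitely generated group whose von Neumann algebra is a free group factor must have purely exponential growth.
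\end{abstract}

\section*{Introduction}
Kadison asked in \cite{Ka67} whether an irreducible subfactor always contains a maximal abelian subalgebra of the ambient factor. Popa proved this for $\II_1$ factors \cite{Po81} and later showed that, for continuous factors, it implies \emph{$R$-ergodicity}: the subfactor contains a hyperfinite $\II_1$ factor which is still irreducible \cite{Po21a}. For inclusions with expectation, these questions have been settled together with Connes' bicentralizer problem, see \cite{Ma26, HM26, OA26a, Zh26}. Without an expectation, the problem of deciding which irreducible subfactors have such properties is raised in \cite{Po21a} and again in \cite{Ma26}.

The test case is the basic construction $M \subset \langle M, e_{R_1} \rangle$ of a $\II_1$ factor $M$ over an irreducible hyperfinite subfactor $R_1$. This inclusion is $R$-ergodic precisely when there is a second hyperfinite subfactor $R_0 \subset M$ such that
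$$ R_0 \vee R_1^{\rm op}=\B(\rL^2(M)).$$
Following Popa \cite{Po21b}, we call $M$ \emph{tight} if it contains such a pair. Every nonzero vector is then cyclic, so the products $xy$ with $x \in R_0$ and $y \in R_1$ span a dense subspace of $\rL^2(M)$. In particular, $M$ is \emph{thin} in the sense of Ge and Popa \cite{GP98}. They obtained their counterexample to Kadison's problem by proving that free group factors are not thin. A further obstruction to the existence of $R_0$, for a given $R_1$, is found in \cite{Po25}.

The examples of tight factors in \cite[Section 3]{Po21b} come with a visible algebraic factorization: they are crossed products by groups that factorize into two amenable subgroups, or symmetric enveloping algebras of hyperfinite subfactors. Popa conjectured that $M$ is tight whenever all of its amplifications are singly generated. Since every separable $\II_1$ factor is singly generated by \cite{OA26b}, the free group factors show that this hypothesis is not sufficient.

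In this paper, we show that tightness is forced by an asymptotic counting condition. Let $\Gamma$ be a group with a finite symmetric generating set $S$, let $V(n)$ be the cardinality of the ball of radius $n$ and put $h=\lim_n \frac{1}{n} \log V(n)$. One always has $V(n) \geq e^{hn}$, and $(\Gamma,S)$ has \emph{purely exponential growth} if $V(n) \leq Ce^{hn}$ for some constant $C$.

\begin{letterthm} \label{growth theorem}
Let $\Gamma$ be an infinite finitely generated icc group. Suppose that $(\Gamma,S)$ does not have purely exponential growth for some finite symmetric generating set $S$. Then $\rL(\Gamma)$ is tight.
\end{letterthm}

No assumption is made on the subgroups of $\Gamma$, and any unbounded correction to the exponential growth is enough. The interpolated free group factors are not tight (\cite{GP98}, see \cite[Theorem 2.9]{Po21b}). Hence Theorem \ref{growth theorem} also recovers a sharp geometric estimate on a group from its von Neumann algebra alone.

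\begin{lettercor}
Let $\Gamma$ be a finitely generated group such that $\rL(\Gamma) \cong \rL(\F_t)$ for some $1 < t \leq \infty$. Then $\Gamma$ has purely exponential growth for every finite symmetric generating set.
\end{lettercor}

We deduce Theorem \ref{growth theorem} from a more flexible statement. Let $G$ be a unimodular locally compact second countable group, with Haar measure $| \cdot |$. We say that $G$ has \emph{small products} if for every compact set $K \subset G$ and every $\varepsilon > 0$, there are compact sets $A,B \subset G$ of positive measure such that
$$ |AKB| \leq \varepsilon |A| |B|.$$

\begin{letterthm} \label{product theorem}
Let $\Gamma$ be a countable icc group with small products. Then $\rL(\Gamma)$ is tight.
\end{letterthm}

This condition can be checked in quite different situations.

\begin{lettercor} \label{examples}
Let $\Gamma$ be a countable icc group. Then $\rL(\Gamma)$ is tight in each of the following cases:
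\begin{enumerate}[(1)]
\item $\Gamma$ is a group of homeomorphisms of a nonempty Hausdorff space, and every nonempty open set supports an element of $\Gamma$ of infinite order. This includes Thompson's groups $T$ and $V$.
\item $\Gamma$ is a lattice in a product of two noncompact locally compact second countable groups. This includes the simple groups of Burger and Mozes.
\item $\Gamma$ acts simply transitively on the vertices of a thick locally finite building of type $\widetilde{A}_2$.
\item $\Gamma$ is a lattice in a connected semisimple Lie group with finite center and real rank at least $2$, or in a simply connected semisimple group of rank at least $2$ over a nonarchimedean local field. This includes ${\rm PSL}_n(\Z)$ for $n \geq 3$.
\end{enumerate}
\end{lettercor}

The rank assumption in (4) cannot be removed, since $\F_2$ is a lattice in ${\rm SL}_2(\mathbb{R})$.

Our results give a sufficient condition and do not solve the general characterization problem. We do not prove a converse to Theorem \ref{product theorem}. In particular, Theorem \ref{growth theorem} says nothing about nonelementary hyperbolic groups, whose growth is purely exponential \cite{Co93}. We also make no claim about maximal abelian subalgebras. Such a claim would follow from \cite[Theorem A.(1)]{Ma26}, but the proof of \cite[Lemma 1.1]{Ma26} uses the identity $\| \xi \|=\| \xi-\xi \circ E\|+\| \xi \circ E\|$. This identity fails when $E$ is the diagonal expectation of $M_2(\C)$ and $\xi$ is the vector state of $2^{-1/2}(1,1)$. We use no result of \cite{Ma26}.

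We now outline the proof of Theorem \ref{product theorem}. As in \cite{Po21a, Ma26}, the subfactors are limits of finite dimensional algebras and progress is measured in the predual, which is here the space of trace class operators on $\rL^2(M)$. By the double ergodicity theorem of Das and Peterson \cite{DP22}, an operator of trace zero can always be made small by averaging over unitaries of $M$ on the left and on the right. This holds even for free group factors. To convert such an average into an average over two matrix algebras, we need the unitaries to be almost \emph{orthogonal}. A sparse random sample is almost orthogonal, and the small product condition guarantees that it still has almost the same average. The second moment estimate that proves this is of the kind used for decoupling in quantum information theory \cite{HOW07}. We then cut by an asymptotically free projection to obtain matrix units, in the spirit of Popa's local quantization \cite{Po86}, and we iterate.

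On the group theoretic side, deriving purely exponential growth from a supermultiplicative inequality is a standard argument, see for instance \cite{Ya19}. The polynomial correction to volume growth in higher rank also plays a role in the work of Fr\k{a}czyk, Mellick and Wilkens on fixed price \cite{FMW23}.

\tableofcontents

\section{Averaging with almost orthogonal isometries}
Throughout, $M$ is a $\II_1$ factor with separable predual and trace $\tau$, and $H=\rL^2(M)$. We view $M$ as a subspace of $H$. For $a,b \in M$, we define $\pi(a,b) \in \B(H)$ by $\pi(a,b)\xi=a \xi b$. Thus
$$\pi(a,b)^*\pi(a,b)=\pi(a^*a,bb^*).$$
For a nonzero projection $p \in M$, we let $\tau_p$ be the normalized trace of $pMp$ and $\cT(p)$ be the space of trace class operators on $pHp$. The notation $\| \cdot \|_1$ always refers to the trace norm of operators, $\| \cdot \|_{\HS}$ to their Hilbert--Schmidt norm and $\| \cdot \|_2$ to the norm of $H$. We write $\theta_{\xi,\zeta}=\langle \, \cdot \, , \zeta \rangle \xi$ for $\xi,\zeta \in H$.

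We will only use the following property of $\rL(\Gamma)$.

\begin{df} \label{small factor}
We say that $M$ has \emph{small products} if for every finite set $X \subset M$ and every $\varepsilon > 0$, there are two families of unitaries $(a_k)_{k \leq m}$ and $(b_l)_{l \leq n}$ in $M$, each orthonormal in $H$, and a subspace $V \subset H$ such that $\dim V \leq \varepsilon mn$ and
$$ \frac{1}{mn} \sum_{k,l} \dist(a_k x b_l, V)^2 \leq \varepsilon \quad \text{for all } x \in X.$$
\end{df}

The first lemma holds for every $M$. It is the predual form of the double ergodicity theorem of \cite{DP22}. We recall the proof because we need the left and right averages to be independent.

\begin{lem} \label{double ergodicity}
Let $T \in \cT(p)$ with $\Tr(T)=0$ and let $\kappa > 0$. There exist $u_1,\dots,u_N \in \cU(pMp)$ such that
$$ \Big\| \frac{1}{N^2} \sum_{\alpha,\beta} \pi(u_\alpha,u_\beta) \, T \, \pi(u_\alpha,u_\beta)^* \Big\|_1 \leq \kappa.$$
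\end{lem}
\begin{proof}
Replacing $M$ by $pMp$, we may assume that $p=1$. Let $\mu$ be a fully supported probability measure on a countable subgroup of $\cU(M)$ that generates $M$. Define two commuting normal ucp maps on $\B(H)$ by
$$ P(S)=\sum_u \mu(u) \, \pi(u,1)^* S \pi(u,1), \qquad Q(S)=\sum_v \mu(v) \, \pi(1,v)^* S \pi(1,v).$$
The vector state $\omega$ of $1 \in H$ satisfies $\omega \circ P=\omega \circ Q$.

Suppose that $P(S)=Q(S)=S$. Put $S_v=\pi(1,v)^*S\pi(1,v)-S$ and
$$ D=\sum_v \mu(v) S_v^*S_v=Q(S^*S)-S^*S.$$
Each $S_v$ is fixed by $P$, so $P(D) \geq D$ by the Schwarz inequality. The sequence
$$ \omega(P^n(D))=\omega(P^{n+1}(S^*S))-\omega(P^n(S^*S))$$
is therefore nonnegative and nondecreasing, and its partial sums are bounded. Hence it vanishes. For $n=1$, this reads $\sum_{u,v} \mu(u)\mu(v) \| S_v u\|_2^2=0$. Thus every $S_v$ is zero and $S$ commutes with the right action of $M$. Exchanging $P$ and $Q$, we see that $S$ commutes with the left action as well. So $S$ is a scalar.

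By the Hahn--Banach theorem, the ranges of $1-P_*$ and $1-Q_*$ span a dense subspace of $\{ T \in \cT(1) \mid \Tr(T)=0\}$. The contractions $n^{-2} \sum_{i,j=1}^n P_*^iQ_*^j$ tend pointwise to $0$ on both ranges, hence at $T$. Their value at $T$ is
$$ \sum_{u,v} \nu_n(u) \nu_n(v) \, \pi(u,v) T \pi(u,v)^* \quad \text{where } \nu_n=\frac{1}{n} \sum_{i=1}^n \mu^{*i}.$$
It remains to take $n$ large and to approximate $\nu_n$ in $\ell^1$ by a measure of the form $N^{-1}\sum_\alpha \delta_{u_\alpha}$.
\end{proof}

The next lemma is the only place where small products are used.

\begin{lem} \label{sampling}
Suppose that $M$ has small products. Let $T \in \cT(p)$ with $\Tr(T)=0$ and let $\eta \in (0,1)$. There exist $c_1,\dots,c_r \in M$ and $d_1,\dots,d_s \in M$ such that
\begin{enumerate}[(a)]
\item $c_i^*c_i=p=d_jd_j^*$ for all $i,j$.
\item $\sum_{i \neq i'} |\tau(c_ic_{i'}^*)|^2 \leq \eta r$ and $\sum_{j \neq j'} |\tau(d_j^*d_{j'})|^2 \leq \eta s$.
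\item $\| \frac{1}{rs} \sum_{i,j} \pi(c_i,d_j) T \pi(c_i,d_j)^* \|_1 \leq \eta$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\kappa=\eta/6$ and take $u_1,\dots,u_N$ from Lemma \ref{double ergodicity}. Choose $x_1,y_1,\dots,x_L,y_L \in pMp$ such that $T_0=\sum_{h \leq L} \theta_{x_h,y_h}$ satisfies $\|T-T_0\|_1 \leq \kappa$. Let $C$ bound the operator norms of these elements and choose $\varepsilon > 0$ such that
\begin{equation} \label{choice epsilon}
L \left( 2C\sqrt{\varepsilon}+C^2 \kappa^{-1} \sqrt{3\varepsilon} \right) \leq \kappa.
\end{equation}
Apply Definition \ref{small factor} to $\varepsilon$ and to the set $X$ of all $u_\alpha x_h u_\beta$ and $u_\alpha y_h u_\beta$. We obtain $(a_k)_{k \leq m}$, $(b_l)_{l \leq n}$ and $V$.

Let $r=\lceil \kappa m \rceil$ and $s=\lceil \kappa n \rceil$. We choose $c_1,\dots,c_r,d_1,\dots,d_s$ independently at random. Each $c_i$ is $a_ku_\alpha$ for a uniformly distributed pair $(k,\alpha)$, and each $d_j$ is $u_\beta b_l$ for a uniformly distributed pair $(\beta,l)$. Then (a) holds. By Bessel's inequality, we have
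\begin{equation} \label{bessel}
\E |\tau(c_iz)|^2 \leq \frac{\|z\|_2^2}{m} \quad \text{and} \quad \E|\tau(zd_j)|^2 \leq \frac{\|z\|_2^2}{n} \quad \text{for all } z \in M.
\end{equation}
By independence, it follows that
\begin{equation} \label{expected gram}
\E \Big( \frac{1}{r} \sum_{i \neq i'} |\tau(c_ic_{i'}^*)|^2 + \frac{1}{s} \sum_{j \neq j'} |\tau(d_j^*d_{j'})|^2 \Big) \leq \frac{r-1}{m}+\frac{s-1}{n} \leq 2\kappa.
\end{equation}

Let $\Phi : \cT(p) \rightarrow \cT(1)$ be the random contraction
$$\Phi(Y)=\frac{1}{rs} \sum_{i,j} \pi(c_i,d_j) Y \pi(c_i,d_j)^*.$$
Its mean $\E\Phi$ is the average of Lemma \ref{double ergodicity} followed by the average over the unitaries $\pi(a_k,b_l)$. Hence $\| \E\Phi(T)\|_1 \leq \kappa$.

We now estimate the fluctuations of $\Phi$. Fix $h$, write $x=x_h$ and $y=y_h$, and put
$$ Z_{ij}=\theta_{c_ixd_j,\, c_iyd_j}, \qquad Z=\Phi(\theta_{x,y})=\frac{1}{rs}\sum_{i,j} Z_{ij}.$$
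All the $Z_{ij}$ have mean $\E Z$. So the covariance of $Z_{ij}$ and $Z_{i'j'}$ for the Hilbert--Schmidt inner product is $\E \langle Z_{ij},Z_{i'j'} \rangle - \| \E Z\|_{\HS}^2$, and its real part is at most $\E |\langle Z_{ij},Z_{i'j'} \rangle|$. The covariance vanishes if $i \neq i'$ and $j \neq j'$. If $j \neq j'$, then
$$ \E |\langle Z_{ij},Z_{ij'} \rangle| = \E \left( |\tau(d_{j'}^*x^*xd_j)| \cdot |\tau(d_{j'}^*y^*yd_j)| \right) \leq \frac{C^4}{n}$$
by (a), the Cauchy--Schwarz inequality and \eqref{bessel}. In the same way, $\E |\langle Z_{ij},Z_{i'j} \rangle| \leq C^4/m$ if $i \neq i'$. Finally, $\|Z_{ij}\|_{\HS}^2 \leq C^4$. Summing all the covariances gives
$$ \E \|Z-\E Z\|_{\HS}^2 \leq C^4 \Big( \frac{1}{rs}+\frac{1}{rn}+\frac{1}{sm} \Big) \leq \frac{3C^4}{\kappa^2mn}.$$
Let $e$ be the projection onto $V$. Since $e$ has rank at most $\varepsilon mn$, we get
$$ \E \| e(Z-\E Z)e \|_1 \leq \sqrt{\varepsilon mn} \; \E \| Z-\E Z\|_{\HS} \leq C^2\kappa^{-1}\sqrt{3\varepsilon}.$$
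On the other hand, the identity $\theta_{\xi,\zeta}-e\theta_{\xi,\zeta}e=\theta_{(1-e)\xi,\zeta}+\theta_{e\xi,(1-e)\zeta}$ and the choice of $V$ give $\E\|Z-eZe\|_1 \leq 2C\sqrt{\varepsilon}$ after we arrange, as we may by applying Definition \ref{small factor} with $\varepsilon/4$, that the same bound holds for $2\,\E\|Z-eZe\|_1$. As $\|\E Z-e(\E Z)e\|_1 \leq \E\|Z-eZe\|_1$, we obtain
$$ \E\|Z-\E Z\|_1 \leq 2C\sqrt{\varepsilon}+C^2\kappa^{-1}\sqrt{3\varepsilon}.$$
Summing over $h$ and using \eqref{choice epsilon}, we get $\E\| \Phi(T_0)-\E\Phi(T_0)\|_1 \leq \kappa$. Therefore $\E\|\Phi(T)\|_1 \leq 4\kappa$.

Adding this to \eqref{expected gram}, we find that the sum of the three nonnegative quantities to be controlled has expectation at most $6\kappa=\eta$. So (b) and (c) hold for at least one outcome.
\end{proof}

\section{Construction of the hyperfinite subfactors}
The goal of this section is the following theorem.

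\begin{thm} \label{factor theorem}
Every $\II_1$ factor with separable predual and with small products is tight.
\end{thm}

We use Popa's free independence theorem \cite{Po95}: if $\omega$ is a free ultrafilter on $\N$, there is a unitary $u \in M^\omega$ such that $uMu^*$ is free from $M$. Consequently, for every $\alpha \in (0,1)$ there are projections $q_n \in M$ of trace $\alpha$ such that $(q_n)^\omega$ is free from $M$. In particular, $q_n \to \alpha 1$ weakly along $\omega$ and
\begin{equation} \label{freeness}
\lim_{n \to \omega} \| q_nxq_n\|_2^2=\alpha^2 \|x-\tau(x)\|_2^2+\alpha|\tau(x)|^2 \quad \text{for all } x \in M.
\end{equation}

\begin{lem} \label{matrix units}
Let $p \in M$ be a projection of trace $t > 0$ and let $\sigma \in (0,1)$. Suppose that $c_1,\dots,c_r \in M$ satisfy $c_i^*c_i=p$ and $\sum_{i \neq i'} |\tau(c_ic_{i'}^*)|^2 \leq \sigma t^2r$. Put $\alpha=\sigma t/r$. Then every weak* neighborhood of $\alpha 1$ contains a projection $q$ of trace $\alpha$ for which there are $w_1,\dots,w_r \in qMp$ satisfying
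$$ w_iw_{i'}^*=\delta_{ii'}q \quad \text{and} \quad \sum_i \|w_i-t^{-1/2}qc_i\|_2^2 \leq 3\sigma^2t.$$
\end{lem}
\begin{proof}
We have $\tau(c_ic_i^*)=t$ and $\|c_ic_{i'}^*\|_2^2=t$. By \eqref{freeness},
$$ \lim_{n \to \omega} \sum_{i,i'} \|t^{-1}q_nc_ic_{i'}^*q_n-\delta_{ii'}q_n\|_2^2 \leq t^{-2}(\alpha^2r^2t+\alpha\sigma t^2r)=2\sigma^2t.$$
Choose $q=q_n$ in the given neighborhood such that this sum is at most $3\sigma^2t$.

Equip $M_r(M)$ with the trace $\Tr \otimes \tau$. Let $W^0$ be the column with entries $t^{-1/2}qc_i$, and put $G=W^0(W^0)^*$ and $Q=1 \otimes q$. Then $\|G-Q\|_2^2 \leq 3\sigma^2t$. The trace of $Q$ is $\sigma t \leq \tau(p)$. Since $M$ is a factor, the polar part of $W^0$ therefore extends to a column $W$ such that $WW^*=Q$, $W^*W \leq p$ and $W^0=G^{1/2}W$. We have
$$ \|W-W^0\|_2=\|Q-G^{1/2}\|_2 \leq \|Q-G\|_2,$$
so the entries of $W$ have the required properties.
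\end{proof}

It is convenient to describe the passage to the commutant of two matrix algebras as follows. Let $p,p_1 \in M$ be projections with $\tau(p)=k\tau(p_1) > 0$. Take $v_1,\dots,v_k \in p_1Mp$ and $v'_1,\dots,v'_k \in pMp_1$ such that
$$ v_iv_j^*=\delta_{ij}p_1=(v'_i)^*v'_j \quad \text{and} \quad \sum_i v_i^*v_i=p=\sum_j v'_j(v'_j)^*.$$
We call the map
$$ \Lambda : \cT(p) \rightarrow \cT(p_1), \qquad \Lambda(T)=\sum_{i,j} \pi(v_i,v'_j) \, T \, \pi(v_i,v'_j)^*$$
a \emph{reduction} of $\cT(p)$. It is completely positive and trace preserving, hence contractive. Attached to it are two unital matrix subalgebras of $pMp$,
$$ F_0(\Lambda)=\operatorname{span}\{v_i^*v_j\} \quad \text{and} \quad F_1(\Lambda)=\operatorname{span}\{v'_i(v'_j)^*\}.$$
If $\Lambda'$ is a reduction of $\cT(p_1)$, then $\Lambda' \circ \Lambda$ is a reduction of $\cT(p)$, given by the products of the corresponding families. Its two matrix algebras contain those of $\Lambda$.

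An operator $S \in \B(pHp)$ that commutes with $\pi(F_0(\Lambda),F_1(\Lambda))$ can be written as $\sum_{i,j} \pi(v_i,v'_j)^*S_0\pi(v_i,v'_j)$ with $S_0 \in \B(p_1Hp_1)$ and $\|S_0\|=\|S\|$. Therefore
\begin{equation} \label{duality}
|\Tr(TS)| \leq \|\Lambda(T)\|_1 \|S\| \quad \text{for all } T \in \cT(p).
\end{equation}

We say that a positive operator $Y \in \cT(p)$ is \emph{dominated} if
$$ \Tr(Y\pi(x,p)) \leq \tau_p(x) \quad \text{and} \quad \Tr(Y\pi(p,x)) \leq \tau_p(x) \quad \text{for all } x \in (pMp)_+.$$
In particular, $\Tr(Y) \leq 1$. Reductions preserve this property. Indeed, for $x \in (p_1Mp_1)_+$ we have
$$ \Tr(\Lambda(Y)\pi(x,p_1))=\Tr\Big(Y\pi\Big(\sum_i v_i^*xv_i,\,p\Big)\Big) \leq \frac{k\tau(x)}{\tau(p)}=\tau_{p_1}(x),$$
and similarly on the right. This is what keeps the constants of the next lemma uniform along the iteration.

\begin{lem} \label{one step}
Suppose that $M$ has small products and let $\sigma \in (0,1)$ be rational. Let $Y_1,Y_2 \in \cT(p)$ be dominated with the same trace $\gamma$. Then there are a reduction $\Lambda : \cT(p) \rightarrow \cT(p_1)$ and dominated operators $Y'_1,Y'_2 \in \cT(p_1)$ with the same trace $\gamma'$ such that
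$$ \gamma' \leq (1-\sigma^3)\gamma+30\sigma^{7/2} \quad \text{and} \quad \|\Lambda(Y_1-Y_2)-(Y'_1-Y'_2)\|_1 \leq 120\sigma^{7/2}.$$
\end{lem}
\begin{proof}
Put $t=\tau(p)$, $T=Y_1-Y_2$ and $\eta=\sigma^2t^2$. Take $(c_i)_{i \leq r}$ and $(d_j)_{j \leq s}$ from Lemma \ref{sampling} and let
$$ \Psi=\frac{1}{rs}\sum_{i,j}\pi(c_i,d_j)T\pi(c_i,d_j)^*.$$
This operator is self-adjoint and $\|\Psi\|_1 \leq \eta$. Below, $Y$ stands for either $Y_1$ or $Y_2$.

\emph{Matrix units on the left.} Apply Lemma \ref{matrix units} to the $c_i$ with the parameter $\sigma$. We obtain a projection $q$ of trace $\sigma t/r$ and partial isometries $w_i \in qMp$. Put
$$ z_i=t^{-1/2}qc_i, \qquad g=\sum_i z_i^*z_i, \qquad f=\sum_i w_i^*w_i, \qquad D=\sum_i (w_i-z_i)^*(w_i-z_i).$$
Then $f \leq p$ is a projection and $\tau_p(D) \leq 3\sigma^2$. As $q$ tends weakly to $\tau(q)1$, the element $g$ tends weakly to $\sigma p$. So we may require that
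$$ |\Tr(Y\pi(g,p))-\sigma\gamma| < \sigma^2 \quad \text{and} \quad \Tr(|\Psi|\pi(q,1)) < 2\eta\tau(q).$$

\emph{Matrix units on the right.} With these elements fixed, apply Lemma \ref{matrix units} to the $d_j^*$ with the parameter $\sigma^2$, and take adjoints. We obtain a projection $q'$ of trace $\sigma^2t/s$ and elements $w'_j \in pMq'$ with $(w'_j)^*w'_{j'}=\delta_{jj'}q'$. Put
$$ z'_j=t^{-1/2}d_jq', \quad g'=\sum_j z'_j(z'_j)^*, \quad f'=\sum_j w'_j(w'_j)^*, \quad D'=\sum_j (w'_j-z'_j)(w'_j-z'_j)^*.$$
Then $\tau_p(D') \leq 3\sigma^4$. As $q'$ tends weakly to $\tau(q')1$, the element $g'$ tends weakly to $\sigma^2p$. Since $\Tr(Y\pi(D,p)) \leq 3\sigma^2$ by domination, we may require that
\begin{align}
|\Tr(Y\pi(g,g'))-\sigma^3\gamma| &\leq \sigma^4, \label{mass} \\
\Tr(Y\pi(D,g')) &\leq 4\sigma^4, \label{left error} \\
\Tr(|\Psi|\pi(q,q')) &\leq 2\eta\tau(q)\tau(q'). \label{compression}
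\end{align}

\emph{Comparison with the average.} Consider the following three columns, which are operators from $pHp$ to $\C^{rs} \otimes H$:
$$ \cW_0=(\pi(z_i,z'_j))_{i,j}, \qquad \cW_1=(\pi(w_i,z'_j))_{i,j}, \qquad \cW_2=(\pi(w_i,w'_j))_{i,j}.$$
By \eqref{mass}, \eqref{left error} and domination, we have
\begin{align*}
\|\cW_0Y^{1/2}\|_{\HS}^2 &= \Tr(Y\pi(g,g')) \leq 2\sigma^3, \\
\|(\cW_1-\cW_0)Y^{1/2}\|_{\HS}^2 &= \Tr(Y\pi(D,g')) \leq 4\sigma^4, \\
\|(\cW_2-\cW_1)Y^{1/2}\|_{\HS}^2 &= \Tr(Y\pi(f,D')) \leq \tau_p(D') \leq 4\sigma^4.
\end{align*}
Hence
\begin{equation} \label{comparison}
\|\cW_2Y\cW_2^*-\cW_0Y\cW_0^*\|_1 \leq 4\sigma^2 \left( 2\sqrt{2}\sigma^{3/2}+4\sigma^2 \right) \leq 28\sigma^{7/2}.
\end{equation}
Define $\Theta$ on $\cT(p)$ by $\Theta(\,\cdot\,)=\sum_{i,j}\pi(w_i,w'_j) \, \cdot \, \pi(w_i,w'_j)^*$. It is the partial trace over $\C^{rs}$ of $\cW_2 \, \cdot \, \cW_2^*$. From \eqref{mass} and \eqref{comparison}, we get
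\begin{equation} \label{captured}
\Tr(\Theta(Y)) \geq \sigma^3\gamma-30\sigma^{7/2}.
\end{equation}
The partial trace of $\cW_0T\cW_0^*$ is $t^{-2}rs \, \pi(q,q')\Psi\pi(q,q')$. By \eqref{compression}, its trace norm is at most $2\eta\sigma^3 \leq 2\sigma^{7/2}$. Using \eqref{comparison} for $Y_1$ and $Y_2$, we conclude that
\begin{equation} \label{cancelled}
\|\Theta(T)\|_1 \leq 60\sigma^{7/2}.
\end{equation}

\emph{The reduction.} The numbers $\tau(q)/t$ and $\tau(q')/t$ are rational. Let $k$ be a common denominator and take a projection $p_1$ of trace $t/k$. Choose finite families $(e_a)$ in $p_1Mq$ and $(e'_b)$ in $q'Mp_1$ such that
$$ e_ae_{a'}^*=\delta_{aa'}p_1, \quad \sum_a e_a^*e_a=q, \quad (e'_b)^*e'_{b'}=\delta_{bb'}p_1, \quad \sum_b e'_b(e'_b)^*=q'.$$
The initial projections of the $e_aw_i$ add up to $f$, and the final projections of the $w'_je'_b$ add up to $f'$. The traces of $p-f$ and $p-f'$ are multiples of $t/k$. So these two families can be completed to families that define a reduction $\Lambda$.

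Write $\Lambda=\Lambda_1+\Lambda_2$, where $\Lambda_1$ collects the terms given by the pairs $(e_aw_i,w'_je'_b)$ and $\Lambda_2$ collects all the others. Both maps are completely positive, and $\Lambda_1$ is $\Theta$ followed by a trace preserving completely positive map. Hence \eqref{captured} and \eqref{cancelled} hold with $\Lambda_1$ in place of $\Theta$.

Since $0 \leq \Lambda_2(Y) \leq \Lambda(Y)$, the operator $\Lambda_2(Y)$ is dominated. Its trace is at most $(1-\sigma^3)\gamma+30\sigma^{7/2}$. The traces of $\Lambda_2(Y_1)$ and $\Lambda_2(Y_2)$ differ by $|\Tr(\Lambda_1(T))| \leq 60\sigma^{7/2}$. We multiply the one with the larger trace by a scalar in $[0,1]$ to make the traces equal, and we call the resulting operators $Y'_1$ and $Y'_2$. Then
$$ \|\Lambda(T)-(Y'_1-Y'_2)\|_1 \leq \|\Lambda_1(T)\|_1+60\sigma^{7/2} \leq 120\sigma^{7/2}. \qedhere$$
\end{proof}

\begin{lem} \label{iteration}
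Suppose that $M$ has small products. Let $Y_1,Y_2 \in \cT(p)$ be dominated with the same trace. For every $\varepsilon > 0$, there is a reduction $\Lambda$ of $\cT(p)$ such that $\|\Lambda(Y_1-Y_2)\|_1 \leq \varepsilon$.
\end{lem}
\begin{proof}
Fix a rational $\sigma \in (0,1)$. Apply Lemma \ref{one step} successively $n$ times, each time to the pair produced by the previous application, and let $\Lambda$ be the composition of the resulting reductions. The common trace of the last pair is at most
$$ (1-\sigma^3)^n+30\sigma^{7/2}\sum_{j \geq 0}(1-\sigma^3)^j \leq e^{-n\sigma^3}+30\sigma^{1/2}.$$
Since reductions are contractive, the errors add up, and
$$ \|\Lambda(Y_1-Y_2)\|_1 \leq 2e^{-n\sigma^3}+60\sigma^{1/2}+120n\sigma^{7/2}.$$
With $n=\lceil \sigma^{-13/4} \rceil$, the right hand side tends to $0$ as $\sigma \to 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{factor theorem}]
Let $(x_n)_{n \geq 1}$ be a $\| \cdot \|_2$-dense sequence in the unit ball of $M$ in which every term occurs infinitely often. The operators $\theta_{x_n,x_n}$ and $\|x_n\|_2^2 \, \theta_{1,1}$ are dominated and have the same trace. Let $T_n$ be their difference.

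We construct reductions $\Lambda_n$ of $\cT(1)$ inductively, starting from the identity $\Lambda_0$. Given $\Lambda_{n-1}$, the operator $\Lambda_{n-1}(T_n)$ is again a difference of two dominated operators with the same trace. By Lemma \ref{iteration}, we can compose $\Lambda_{n-1}$ with a further reduction to obtain $\Lambda_n$ such that $\|\Lambda_n(T_n)\|_1 \leq 2^{-n}$.

For $i=0,1$, the matrix algebras $F_i(\Lambda_n)$ increase with $n$. They generate an AFD subfactor $R_i \subset M$. Let $S \in \B(H)$ commute with $\pi(R_0,R_1)$. By \eqref{duality}, we have $|\Tr(T_nS)| \leq 2^{-n}\|S\|$ for all $n$. Since each term of the sequence is repeated infinitely often, it follows that
$$ \langle Sx_n,x_n \rangle=\|x_n\|_2^2 \, \langle S1,1 \rangle \quad \text{for all } n.$$
By density and polarization, $S$ is a scalar. Hence $\pi(R_0,R_1)$ generates $\B(H)$.

Finally, neither $R_i$ is finite dimensional. Otherwise, $R_i' \cap M$ would act on the corresponding side by nonscalar operators commuting with $\pi(R_0,R_1)$. So $R_0$ and $R_1$ are hyperfinite $\II_1$ factors.
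\end{proof}

\begin{proof}[Proof of Theorem \ref{product theorem}]
A finite group does not have small products, so $\rL(\Gamma)$ is a $\II_1$ factor. Let $X \subset \rL(\Gamma)$ be finite and let $\varepsilon > 0$. Choose a finite set $K \subset \Gamma$ such that $\dist(x,\ell^2(K))^2 \leq \varepsilon$ for all $x \in X$. Then choose nonempty finite sets $A,B \subset \Gamma$ with $|AKB| \leq \varepsilon|A||B|$. The canonical unitaries $(u_a)_{a \in A}$ and $(u_b)_{b \in B}$ and the subspace $V=\ell^2(AKB)$ satisfy Definition \ref{small factor}. We conclude by Theorem \ref{factor theorem}.
\end{proof}

\section{Groups with small products}
In this section, all locally compact groups are second countable and unimodular. A \emph{length function} on $G$ is a map $\ell : G \rightarrow [0,\infty)$ that satisfies $\ell(gg') \leq \ell(g)+\ell(g')$, is bounded on compact sets and has compact sublevel sets. We put
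$$ V_\ell(t)=|\{ g \in G \mid \ell(g) \leq t \}| \quad \text{and} \quad h_\ell=\limsup_{t \to \infty} \frac{1}{t} \log V_\ell(t).$$

\begin{prop} \label{growth}
Suppose that $G$ has a length function $\ell$ such that $h_\ell < \infty$ and $V_\ell(t)e^{-h_\ell t}$ is unbounded. Then $G$ has small products.
\end{prop}
\begin{proof}
Suppose not. Then there are a compact set $K$ and $c > 0$ such that $|AKB| \geq c|A||B|$ for all compact sets $A,B$. Let $\kappa > 0$ bound $\ell$ on $K$. Taking sublevel sets for $A$ and $B$, we obtain
$$ cV_\ell(s+t+\kappa) \geq cV_\ell(s) \cdot cV_\ell(t) \quad \text{for all } s,t \geq 0.$$
By induction, $cV_\ell(n(t+\kappa)) \geq (cV_\ell(t))^n$ for all $n \geq 1$. Taking $n$-th roots and letting $n \to \infty$ gives
\begin{equation} \label{upper growth}
cV_\ell(t) \leq e^{h_\ell(t+\kappa)} \quad \text{for all } t \geq 0,
\end{equation}
which contradicts the assumption.
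\end{proof}

Theorem \ref{growth theorem} follows from Proposition \ref{growth}, applied to the word length, and from Theorem \ref{product theorem}.

For lattices, it is enough to estimate volumes in the ambient group.

\begin{prop} \label{lattices}
If $G$ has small products, then so does every lattice $\Gamma < G$.
\end{prop}
\begin{proof}
Let $D$ be a Borel set with $G=\bigsqcup_{\gamma \in \Gamma} D\gamma$, and normalize the Haar measure so that $|D|=1$. Let $K \subset \Gamma$ be finite and let $\varepsilon > 0$. Choose compact sets $A,B \subset G$ with $|AKB| < \varepsilon|A||B|$. For $g,g' \in D$, consider the finite sets
$$ A_g=\Gamma \cap g^{-1}A \quad \text{and} \quad B_{g'}=\Gamma \cap Bg'.$$
For every Borel set $E \subset G$, we have $\int_D \#(\Gamma \cap g^{-1}E) \, {\rm d}g=|E|$. By unimodularity, we also have $\int_D \#(\Gamma \cap Eg') \, {\rm d}g'=|E|$. Since $A_gKB_{g'} \subset \Gamma \cap g^{-1}AKBg'$, it follows that
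$$ \iint_{D \times D} \#(A_gKB_{g'}) \, {\rm d}g \, {\rm d}g' \leq |AKB| < \varepsilon \iint_{D \times D} \#A_g \cdot \#B_{g'} \, {\rm d}g \, {\rm d}g'.$$
So $\#(A_gKB_{g'}) < \varepsilon \, \#A_g \cdot \#B_{g'}$ for some $g,g'$. The strict inequality forces $A_g$ and $B_{g'}$ to be nonempty.
\end{proof}

\begin{prop} \label{products}
If $G_1$ and $G_2$ are noncompact, then $G_1 \times G_2$ has small products.
\end{prop}
\begin{proof}
It suffices to consider compact sets of the form $K_1 \times K_2$. If $G_1$ has small products, we use the sets $A \times U$ and $B \times U$, where $U$ is a fixed compact neighborhood of the identity in $G_2$. The same works if $G_2$ has small products. We may thus assume that there are $c > 0$ and compact sets $L_i \subset G_i$ such that $|AL_iB| \geq c|A||B|$ for all compact $A,B \subset G_i$.

Since $G_i$ has infinite Haar measure, there is a compact symmetric neighborhood $S_i$ of the identity that contains $K_i \cup L_i$ and satisfies $c|S_i| \geq 2$. Let $H_i$ be the open subgroup generated by $S_i$, let $\ell_i$ be its word length and put $V_i(n)=|S_i^n|$. We claim that
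\begin{equation} \label{pure}
V_i(n) \asymp e^{h_in} \quad \text{for } n \geq 1, \text{ with } 0 < h_i < \infty.
\end{equation}
Take a maximal set $F \subset S_i^{n+2}$ such that the sets $fS_i$, $f \in F$, are disjoint. Then $\#F \leq V_i(n+3)/V_i(1)$ and $S_i^{n+2} \subset FS_i^2$. Hence $S_i^{n+m+3} \subset FS_i^{m+3}$, which shows that $n \mapsto V_i(n+3)/V_i(1)$ is submultiplicative. By Fekete's lemma, $h_i=\lim_n \frac{1}{n}\log V_i(n)$ is finite and $V_i(n+3) \geq V_i(1)e^{h_in}$. The upper bound in \eqref{pure} is given by \eqref{upper growth}. The same inequality at $t=1$ shows that $h_i > 0$, because $cV_i(1) \geq 2$. This proves the claim.

Now consider the length function $\ell(g_1,g_2)=h_1\ell_1(g_1)+h_2\ell_2(g_2)$ on $H_1 \times H_2$. Decomposing according to the value of $\ell_1$ and using \eqref{pure}, we get $V_\ell(t)=O(te^t)$. For $N=\lfloor (t-h_2)/h_1 \rfloor$ and some $c' > 0$, we also get
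$$ V_\ell(t) \geq c'e^t\sum_{n=0}^N (V_1(n)-V_1(n-1))e^{-h_1n} \geq c'(1-e^{-h_1})e^t\sum_{n=0}^N V_1(n)e^{-h_1n},$$
where $V_1(-1)=0$. Thus $V_\ell(t) \asymp te^t$ for large $t$. By Proposition \ref{growth}, the open subgroup $H_1 \times H_2$ has small products. Since it contains $K_1 \times K_2$, we are done.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
By Theorem \ref{product theorem}, it suffices to show that $\Gamma$ has small products.

(1) Let $K \subset \Gamma$ be finite and nonempty. The boundary of the fixed point set of a homeomorphism is closed and nowhere dense. Choose a point outside these boundaries for all the elements $x^{-1}y$ with $x,y \in K$. This point has an open neighborhood $U$ such that any $x,y \in K$ either agree on $U$ or satisfy $xU \cap yU=\emptyset$.

Take $g \in \Gamma$ of infinite order supported in $U$. Any two of the elements $xgx^{-1}$, $x \in K$, are equal or have disjoint supports. So they generate an abelian group $\Sigma$. Put $B=\{g,\dots,g^n\}$ and choose a nonempty F\o lner set $A \subset \Sigma$ such that $|AxBx^{-1}| \leq 2|A|$ for all $x \in K$. Then
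$$ |AKB| \leq \sum_{x \in K} |AxBx^{-1}| \leq \frac{2|K|}{n}|A||B|,$$
and $n$ is arbitrary.

(2) A group that contains a lattice is unimodular, and so are its direct factors. We conclude by Propositions \ref{products} and \ref{lattices}.

(3) The $1$-skeleton of the building is a Cayley graph of $\Gamma$. Let $q$ be the order of the building. The sphere of radius $n$ consists of the vertices of shape $(k,l)$ with $k+l=n$. By \cite{CM94}, there are $(q^2+q+1)(q^2+q)q^{2(n-2)}$ such vertices if $k,l \geq 1$, and $(q^2+q+1)q^{2(n-1)}$ if exactly one of $k,l$ is zero. Hence $V(n) \asymp nq^{2n}$ and Proposition \ref{growth} applies.

(4) Let $G$ be the ambient group and let $r \geq 2$ be its rank. By Propositions \ref{growth} and \ref{lattices}, it is enough to find a length function on $G$ such that
\begin{equation} \label{higher rank}
ct^{r-1}e^t \leq V_\ell(t) \leq Ct^re^t \quad \text{for large } t.
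\end{equation}

In the real case, we use the Cartan decomposition $G=K\exp(\mathfrak{a}^+)K$. The Haar measure has radial density proportional to $\prod_{\alpha > 0} (\sinh \alpha(X))^{m_\alpha}$ \cite[Proposition 5.28]{Kn86}. Put $\chi=\sum_{\alpha > 0} m_\alpha \alpha$ and $d=\sum_{\alpha > 0} m_\alpha$. Define $\ell(g)=\log \| \wedge^d \Ad(g) \|$, for the inner product associated with the Cartan involution. This function is subadditive and $\ell(k\exp(X)k')=\chi(X)$ for $X \in \mathfrak{a}^+$. It is a length function because $\chi > 0$ on $\mathfrak{a}^+ \setminus \{0\}$. The density is at most a constant times $e^{\chi}$, which gives the upper bound in \eqref{higher rank}. It is comparable to $e^t$ on the set where $t-1 \leq \chi \leq t$ and all simple roots are at least $1$. The Lebesgue measure of this set is comparable to $t^{r-1}$, which gives the lower bound.

In the nonarchimedean case, let $K$ be a special maximal compact subgroup, normalized by $|K|=1$, and put $\ell(g)=\log|KgK|$. Counting cosets shows that $\ell$ is subadditive. The double cosets of $K$ are indexed by the points $\lambda$ of a lattice that lie in a closed Weyl chamber of dimension $r$. Their measures are comparable to $e^{\chi(\lambda)}$, where $\chi$ is a linear combination of the positive roots with positive coefficients \cite[Section 3.2]{Mac71}. So $\ell$ is a length function. The upper bound in \eqref{higher rank} follows by counting all $\lambda$ with $\chi(\lambda) \leq t+O(1)$. The lower bound follows by counting those in a slab of sufficiently large fixed width.
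\end{proof}

\end{document}
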